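# Null Limit Laws for the Two-Sample Wasserstein Statistic Using Leave-One-Out Stability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the limiting distribution of the quadratic transport cost between two independent uniform samples on the flat torus, in every dimension $d\ge2$. The limit is a weighted sum of exponential variables for $d=2,3$. It is Gaussian with a logarithmic normalization for $d=4$, and Gaussian with a polynomial normalization for $d\ge5$. The variance asymptotics are obtained in each case. The proof adapts a leave-one-out Gaussian comparison developed for cross-validation. The required stability comes from an exact description of the leave-one-out cost in terms of Dirichlet weights and a random spanning tree.

## 1 Introduction

The Wasserstein distance is a standard tool for comparing multivariate samples (Panaretos and Zemel, 2019). For samples of equal size, it pairs the points of one sample with those of the other so that the total squared distance is smallest. When the samples come from the same distribution, this is the random Euclidean bipartite matching problem.

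The expected cost is well understood. Its order in the plane goes back to Ajtai et al. (1984). The planar constant was predicted by Caracciolo et al. (2014) and established by Ambrosio et al. (2019). For higher dimensions, see Barthe and Bordenave (2013) and Goldman and Trevisan (2021).

The fluctuations are harder. Null limit laws are available on the line (del Barrio et al., 2005) and on finite spaces (Sommerfeld and Munk, 2018). The central limit theorem of del Barrio and Loubes (2019) holds in every dimension, but its limiting variance is zero when the two distributions agree. Ledoux (2019) conjectured a non-Gaussian limit for the planar one-sample cost. Goldman and Huesmann (2022), building on Goldman et al. (2021), found the fluctuations of the averaged one-sample displacement for $d=2,3$.

In this paper we determine the null limit law of the two-sample cost for the uniform distribution on the torus, for all $d\ge2$. To our knowledge this was open in each of these dimensions. We claim no priority for the form of the low-dimensional limits, which the predictions above suggest and whose one-sample versions may have been treated in recent preprints. For $d\ge5$ the microscopic structure of the matching can contribute at leading order, and a different argument is needed.

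Our starting point is the analysis of cross-validation by Kissel and Lei (2022), which extends Austern and Zhou (2020). They pair each martingale increment of a statistic with its leave-one-out difference inside a Slepian interpolation, and use stability to show that the resulting covariance is nearly deterministic. Chatterjee (2008) gives a related scheme. For transport, the leave-one-out difference is a loss function fitted on $2n-1$ points and evaluated at the remaining one.

Most of the work is in proving that this loss is stable. We first compute its distribution exactly. A change of variables through dual potentials and the matrix-tree theorem was used for the mean-field assignment problem by Mordant (2026), which we cite from memory. We then prove a version of the asymptotic essential uniqueness of Aldous (2001), adapting an argument of Hutchcroft (2018) on spanning forests.

## 2 Preliminaries

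Let $\mu_n,\mu_n'$ be the empirical measures of two independent uniform samples of size $n$ on $(\mathbb R/\mathbb Z)^d$, and put $S_n=nW_2^2(\mu_n,\mu_n')$.

We work at unit density. Let $L=n^{1/d}$ and $\mathbb T=(\mathbb R/L\mathbb Z)^d$. Let $(Z_1,\dots,Z_{2n})=(X_1,\dots,X_n,Y_1,\dots,Y_n)$ be iid uniform on $\mathbb T$. Then $S_n=F/L^2$, where
$$F=\min_\pi\sum_{i=1}^n\operatorname{dist}(X_i,Y_{\pi(i)})^2 .$$
Write $\mathbb E_a$ for integration over $Z_a$ alone, and define
$$D_a=F-\mathbb E_aF,\qquad \bar D_a=\mathbb E(D_a\mid Z_1,\dots,Z_a).$$
The $\bar D_a$ are the martingale increments of $F$.

**The leave-one-out loss.** Let $w_j$ be the optimal cost of matching $X_1,\dots,X_{n-1}$ to $\{Y_l:l\ne j\}$, and set
$$\phi(x)=\min_j\{\operatorname{dist}(x,Y_j)^2+w_j\}.$$
Shift all $w_j$ by a common constant so that $\int_{\mathbb T}\phi=0$. Then $D_n=\phi(X_n)$. By symmetry every $D_a$ has such a representation.

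**Cells.** Call the lifts of $Y_j$ to $\mathbb R^d$ *sites* with label $j$. Almost surely $Y$ is in general position, meaning that three sites are collinear only if they share a label. The *cell* of a site is the convex polytope on which it attains the minimum defining $\phi$. Let $C_j$ be the cell of a fixed lift of $Y_j$, and put
$$m_j=|C_j|,\qquad \nu=\sum_jm_j\delta_{Y_j}.$$
Let $\tau(x)$ be a minimizing site at $x$, and $v(x)=\tau(x)-x$. Then $\nabla\phi=-2v$ almost everywhere, and $\tau$ maps Lebesgue measure on $\mathbb T$ to $\nu$.

The facets between cells with different labels, taken modulo periods, are the *edges* of a multigraph on $[n]$. If an edge $e$ has area $|e|$ and its two sites are at distance $\ell_e$, we give it the conductance $c_e=|e|/(2\ell_e)$. Exactly two sites are minimizing in the relative interior of a facet.

**Scales.** For a random field, write $\|f\|_p=(n^{-1}\mathbb E\int_{\mathbb T}|f|^p)^{1/p}$. Fix a smooth even probability density $\eta$ supported in the unit ball. Let $G$ be the mean-zero Green function of $-\Delta$ on $\mathbb T$, and put
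$$g=G*\eta,\qquad q(x)=\sum_{i<n}g(x-X_i)-\sum_{j\le n}g(x-Y_j).$$
Let $a_n$ equal $L$, $\sqrt L$, $\sqrt{\log L}$ and $1$ for $d=2$, $d=3$, $d=4$ and $d\ge5$, respectively. Let $b_n=\log L$ for $d=2$ and $b_n=1$ otherwise. Constants $c,C$ never depend on $n$, which is assumed large.

## 3 Main results

We first describe the leave-one-out loss and its stability. The limit theorem follows in Section 3.3, and all proofs are in the appendices.

### 3.1 The distribution of the leave-one-out loss

**Proposition 3.1 (Dirichlet masses and spanning tree).** *Fix $Y$ in general position, and let $X_1,\dots,X_{n-1}$ be iid with a continuous positive density $f$.*

*(a) Almost surely each $X_i$ lies in the relative interior of an edge, and these edges form a spanning tree $\mathcal T$.*

*(b) The vector $(\int_{C_j}f)_{j\le n}$ is uniform on the probability simplex.*

*(c) Suppose $f$ is constant. Given $w$, the law of $\mathcal T$ is proportional to $\prod_{e\in\mathcal T}c_e$. Given $(w,\mathcal T)$, the points are independent and uniform on their edges.*

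Part (b) is a multivariate analogue of the law of uniform spacings. It identifies $\phi$ with the potential that transports Lebesgue measure to a Dirichlet reweighting of $Y$.

### 3.2 Stability

**Proposition 3.2 (First order stability).** *For every $d\ge2$,*
$$\|\phi-2q\|_2\le Cb_n^{1/3}a_n^{2/3}.$$
*If $d\ge5$, then $\|\phi\|_p+\|v\|_p\le C_p$ for every $p<\infty$.*

For $d\le4$ the error is $o(a_n)$, while $q$ has size $a_n$. For $d\ge5$ the bound does not separate the two scales. There we use the following notion in place of the second order stability condition of Kissel and Lei (2022).

**Definition.** A field $\chi$ is *local* if $\chi(x)$ is a bounded function of the two point sets $\{X_i-x\}_{i<n}$ and $\{Y_j-x\}_{j\le n}$ restricted to a ball, where neither the function nor the ball depends on $n$. A field $f$ is *quasi-local* if for every $\varepsilon>0$ some local $\chi$ satisfies $\limsup_n\|f-\chi\|_2\le\varepsilon$.

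**Proposition 3.3 (Stability under distant changes).** *If $d\ge5$, then $v$ and $\phi$ are quasi-local.*

### 3.3 Main theorem

Let $\mathbb Z^d_*$ contain one point from each pair $\{k,-k\}$ of nonzero lattice points. Let $(E_k)$ be iid standard exponential variables.

**Theorem 3.4 (Null limit laws).** *As $n\to\infty$, the following hold, together with convergence of the variances.*

*(a) If $d=2$ or $3$, then*
$$S_n-\mathbb ES_n\rightsquigarrow\frac1{\pi^2}\sum_{k\in\mathbb Z^d_*}\frac{E_k-1}{|k|^2}.$$

*(b) If $d=4$, then*
$$\frac{S_n-\mathbb ES_n}{\sqrt{\log n}}\rightsquigarrow N\Big(0,\frac1{4\pi^2}\Big).$$

*(c) If $d\ge5$, there is $\sigma_d\in(0,\infty)$ such that*
$$n^{2/d-1/2}(S_n-\mathbb ES_n)\rightsquigarrow N(0,\sigma_d^2).$$

**Remark.** Under the null, a theorem of del Barrio–Loubes type gives only $S_n-\mathbb ES_n=o_P(\sqrt n)$. Theorem 3.4 shows that the true scales are $1$, $\sqrt{\log n}$ and $n^{1/2-2/d}$.

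## 4 Discussion

Dimension four is critical because $\sum_k|k|^{-4}$ begins to diverge there. Below it, finitely many Fourier modes carry almost all the variance. Above it, the variance comes from many weakly dependent local contributions.

Our theorem is restricted to the quadratic cost and the uniform distribution on the torus, and it centers at the mean. For $d\ge5$ it gives neither a rate nor a closed form for $\sigma_d$. Proposition 3.1(a,b) already allows other densities, which suggests a route to the general null hypothesis.

## Appendix A. Basic properties

The Fourier coefficients of $g$ are $\hat\eta(\omega)/|\omega|^2$ for $\omega\in(2\pi/L)\mathbb Z^d\setminus\{0\}$. Hence
$$\int g^2\asymp a_n^2,\qquad \sup|g|+\int|\nabla g|^2\le Cb_n,\qquad\sup|\nabla g|\le C.\tag{1}$$
We also use the standard bound $|\nabla G(z)|\le C\operatorname{dist}(z,0)^{1-d}$ and the boundedness of $\Delta^{-1}\partial_k\partial_l$ on $L^s(\mathbb T)$ for $1<s<\infty$. By scaling, both are uniform in $L$.

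The definition of $\phi$ gives
$$\phi(x+z)\le\phi(x)-2v(x)\cdot z+|z|^2,\qquad \phi(\tau(x))\le\phi(x)-|v(x)|^2.\tag{2}$$
Applying the first inequality in both directions shows that $\tau$ is monotone: $(\tau(x)-\tau(x'))\cdot(x-x')\ge0$.

By Proposition 3.1(b), $m$ is independent of $Y$ and can be written as $m_j=nE_j/\sum_lE_l$, with iid standard exponential $E_j$. In particular,
$$m_j=\mathbb E(E_j\mid m),\qquad \mathbb P(m_j<\beta)\le\beta.\tag{3}$$
Jensen's and Rosenthal's inequalities then give, for bounded $f$ and $p\ge2$,
$$\Big\|\int f\,d\nu-\int f\Big\|_p\le C_p\Big\{\Big(\int f^2\Big)^{1/2}+\sup|f|\Big\}.\tag{4}$$
The supremum can be omitted when $p=2$.

## Appendix B. Proof of Theorem 3.4

### B.1 Dimensions two, three and four

Let $\varsigma_a=1$ for $a\le n$ and $\varsigma_a=-1$ otherwise. Put
$$Q=\sum_{a\ne b}\varsigma_a\varsigma_b\,g(Z_a-Z_b).$$
Then $Q-\mathbb E_nQ=2q(X_n)$. The Efron–Stein inequality, symmetry and Proposition 3.2 give
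$$\operatorname{Var}(F-Q)\le2n\|\phi-2q\|_2^2=o(na_n^2).$$
On the other hand, $\mathbb EQ=0$ and $\operatorname{Var}Q=4(2n-1)\int g^2\asymp na_n^2$. It therefore suffices to prove the claims for $Q/L^2$.

With $\hat Z_k=(2n)^{-1/2}\sum_a\varsigma_ae^{2\pi ik\cdot Z_a/L}$, we have
$$\frac Q{L^2}=\sum_{k\in\mathbb Z^d_*}\frac{\hat\eta(2\pi k/L)}{\pi^2|k|^2}\big(|\hat Z_k|^2-1\big).\tag{5}$$
The variables $|\hat Z_k|^2$ are uncorrelated, with variance $1-1/(2n)$. By the multivariate central limit theorem, any finite collection of them converges to independent standard exponentials. For $d\le3$ the tails of (5) are uniformly small in $L^2$. This proves (a).

For $d=4$, (5) gives $\operatorname{Var}(Q/L^2)\sim\pi^{-2}\log L=(\log n)/(4\pi^2)$. We apply Theorem 1 of Hall (1984). It states that a degenerate $U$-statistic of $n$ iid observations with symmetric kernel $H$ is asymptotically normal if
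$$\operatorname{tr}(H^4)+n^{-1}\mathbb EH^4=o\big((\mathbb EH^2)^2\big),$$
where the trace refers to the integral operator with kernel $H$.

Take the pairs $(X_i,Y_i)$ as observations, and let
$$H\big((x,y),(x',y')\big)=g(x-x')+g(y-y')-g(x-y')-g(y-x').$$
Then $Q/2$ is the corresponding $U$-statistic minus $\sum_ig(X_i-Y_i)$. The last sum has the negligible variance $\int g^2$. The nonzero eigenvalues of $H$ are $2\hat\eta(\omega)/(n|\omega|^2)$. Together with (1), this gives
$$\mathbb EH^2\asymp n^{-1}\log n,\qquad\operatorname{tr}(H^4)\le Cn^{-2},\qquad\mathbb EH^4\le Cn^{-1}\log n.$$
Hall's condition holds, which proves (b).

### B.2 Dimensions five and higher

**Interpolation.** This step follows Kissel and Lei (2022). Set
$$W=\frac{F-\mathbb EF}{\sqrt n},\qquad\Gamma=\frac1n\sum_a\bar D_aD_a,$$
so that $\mathbb E\Gamma=\operatorname{Var}W$. The variable $W-D_a/\sqrt n$ does not depend on $Z_a$, and $\mathbb E_a\bar D_a=0$. Thus, for smooth $f$ with bounded derivatives,
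$$\mathbb E[Wf(W)]=n^{-1/2}\sum_a\mathbb E\big[\bar D_a\{f(W)-f(W-D_a/\sqrt n)\}\big]=\mathbb E[\Gamma f'(W)]+O\big(n^{-1/2}\sup|f''|\big).$$
The remainder uses $\|\phi\|_3\le C$.

Let $\mathcal N\sim N(0,\sigma^2)$ be independent of the data. Differentiating $\mathbb Eh(\sqrt tW+\sqrt{1-t}\,\mathcal N)$ in $t$ and using the last display gives
$$|\mathbb Eh(W)-\mathbb Eh(\mathcal N)|\le\tfrac12\sup|h''|\;\mathbb E|\Gamma-\sigma^2|+Cn^{-1/2}\sup|h'''|.$$
It remains to show that $\Gamma$ converges in $L^1$ to a positive constant.

**Concentration.** Choose a local $\chi$ within $\varepsilon\le1$ of $\phi$, by Proposition 3.3. Let $\chi_a$ be the corresponding approximation of $D_a$. Define $\bar\chi_a=\mathbb E(\chi_a\mid Z_1,\dots,Z_a)$ and $\Gamma^\chi=n^{-1}\sum_a\bar\chi_a\chi_a$. By Cauchy–Schwarz,
$$\limsup_n\mathbb E|\Gamma-\Gamma^\chi|\le C\varepsilon .$$

Resampling $Z_b$ changes the $a$th summand only if $Z_a$ is within a fixed distance of the old or new value of $Z_b$. The number of such $a$ has bounded second moment. Efron–Stein gives $\operatorname{Var}\Gamma^\chi=O(1/n)$.

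Also $\mathbb E[\bar\chi_a\chi_a]=\mathbb E[\chi_a\chi_a']$, where $\chi_a'$ is computed after resampling $Z_{a+1},\dots,Z_{2n}$. When $a/n\to t\in(0,2)\setminus\{1\}$, the retained, discarded and new points near $Z_a$ converge in total variation to independent Poisson processes. By dominated convergence, $\mathbb E\Gamma^\chi$ has a limit. Letting $\varepsilon\to0$ shows that $\Gamma$ converges in $L^1$ to a finite constant $\sigma_d^2$.

**Positivity.** The set $C_j\cap\{|v|\le r,\ |\phi|\le\delta\}$ lies in a spherical shell of volume at most $Cr^{d-2}\delta$. Therefore
$$\mathbb P(|\phi(X_n)|\le\delta)\le Cr^{d-2}\delta+Cr^{-2}.$$
Taking $r$ large and then $\delta$ small gives $\|\phi\|_2\ge c_0>0$.

Choose $\chi$ with $\|\phi-\chi\|_2\le c_0/8$ for large $n$. If $a\ge(2-t)n$, then $\mathbb P(\chi_a\ne\chi_a')\le C_\chi t$. For small fixed $t$ this gives $\|\chi_a-\bar\chi_a\|_2\le c_0/4$, and hence $\|\bar D_a\|_2\ge c_0/2$. Thus $\sigma_d^2\ge tc_0^2/4$, which proves (c). ∎

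## Appendix C. Proofs for the leave-one-out loss

### C.1 Proof of Proposition 3.1

Cells and edges can be defined for any weight vector $w$. In this proof we normalize by $w_n=0$. Call $(w,x_1,\dots,x_{n-1})$ *admissible* if the $x_i$ lie in the relative interiors of edges $e_i$ that form a spanning tree.

**The points determine the weights.** Take an admissible configuration. Every matching of the $x_i$ to $\{Y_l:l\ne j\}$ costs at least
$$\sum_i\phi(x_i)-\sum_lw_l+w_j .$$
Equality holds when we root the tree at $j$ and match each $x_i$ to the child endpoint of $e_i$. So $w$ is, up to a constant, the vector of optimal costs defined in Section 2.

**Change of variables.** Fix the pair of sites defining each $e_i$. The coordinate of $x_i$ normal to $e_i$ is a constant plus the difference of the two weights divided by $2\ell_{e_i}$. On a tree, the map from $(w_1,\dots,w_{n-1})$ to these differences has determinant $\pm1$. Hence, on admissible configurations,
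$$\prod_if(x_i)\,dx_i=dw\prod_i\frac{f(x_i)}{2\ell_{e_i}}\,\mathcal H^{d-1}(dx_i).\tag{6}$$

Put $c_e^f=(2\ell_e)^{-1}\int_ef$. Integrate over the $x_i$ and sum over trees and their labellings. The resulting measure on weights is
$$(n-1)!\sum_{\mathcal T}\prod_{e\in\mathcal T}c^f_e\,dw.\tag{7}$$
Its mass is the probability that the sample is admissible, so it is at most one.

**The masses.** The map $w\mapsto p=(\int_{C_j}f)_{j<n}$ is Lipschitz. Changing one weight moves each adjacent edge at normal speed $1/(2\ell_e)$. The derivative of the map is therefore minus the reduced graph Laplacian with conductances $c_e^f$. By the matrix-tree theorem, (7) equals $(n-1)!\,|\det(\partial p/\partial w)|\,dw$.

By Kantorovich duality, every vector of positive masses with sum one is attained by some $w$ (see Aurenhammer et al., 1998). The area formula shows that the image of (7) dominates $(n-1)!\,dp$ on the simplex, which is a probability measure. The two measures must therefore be equal. This proves (a) and (b), and (c) follows from (6). ∎

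### C.2 Proof of Proposition 3.2

Let $u=-g*\nu$, so that $\Delta u=\nu*\eta-1$. Let $N(x)=\nu(B(x,4))$. By (1) and (4), for every finite $r$,
$$\|u\|_r\le Ca_n,\qquad\|\nabla u\|_r^2\le Cb_n,\qquad\|N\|_r+\|N\circ\tau\|_r\le C.\tag{8}$$
The last bound uses $\int N^r\,d\nu\le C\int\nu(B(x,5))^{r+1}dx$.

Fix an odd integer $p\ge3$. Put $s=p-\frac12$ and $V=1+\|v\|_{2p}^2$, which is finite because $|v|\le L\sqrt d$.

**Step 1: bounding $\phi$ by $v$.** Put $\tau_t(x)=x+tv(x)$ and define the matrix field
$$\Sigma[v](z)=\int_0^1(1-t)\int_{\mathbb R^d}\eta(z-\tau_t(x))\,v(x)v(x)^{\mathsf T}dx\,dt.$$
Taylor's formula applied to $\int\{\eta(z-\tau(x))-\eta(z-x)\}dx$, with $v=-\nabla\phi/2$, gives
$$\Delta u=\tfrac12\Delta(\phi*\eta)+\sum_{k,l}\partial_k\partial_l\Sigma_{kl}[v].$$
Thus
$$\phi*\eta=2u-2\sum_{k,l}\Delta^{-1}\partial_k\partial_l\Sigma_{kl}[v].\tag{9}$$

Monotonicity of $\tau$ implies
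$$|\tau_t(x)-\tau_t(x')|\ge\max\{(1-t)|x-x'|,\ t|\tau(x)-\tau(x')|\}.$$
Treating $t\le1/2$ and $t>1/2$ separately, we get $\int\eta(z-\tau_t(x'))dx'\le C(1+N(\tau(x)))$ whenever $\eta(z-\tau_t(x))\ne0$. Hölder's inequality now gives
$$\int_{\mathbb T}|\Sigma[v]|^s\le C\int_{\mathbb T}|v|^{2s}(1+N\circ\tau)^{s-1}.$$
Since $s<p$, (8) yields $\|\Sigma[v]\|_s\le CV$. Moreover $\|\phi-\phi*\eta\|_s\le2\|v\|_s$. By (9),
$$\|\phi-2u\|_s\le CV.\tag{10}$$

**Step 2: bounding $v$ by $\phi$.** For real $t$ and $b\ge0$ we have $t^p-(t-b)^p\ge cb(|t|+b)^{p-1}$. The second inequality in (2) therefore gives
$$c\int|v|^2(|\phi|+|v|^2)^{p-1}\le\int\phi^p-\int\phi^pd\nu=p\int\phi^{p-1}\nabla\phi\cdot\nabla u+\int(\phi^p*\eta-\phi^p)\,d\nu .$$
By Young's inequality, the first term on the right is at most half the left side plus $C\int|\phi|^{p-1}|\nabla u|^2$.

For the second term, let $\Lambda=1+|\phi|+|v|^2$. Raise the first inequality in (2) to the power $p$ and average against $\eta$. The term linear in $z$ vanishes, so
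$$\phi^p*\eta-\phi^p\le C\Lambda^{p-1}.$$
Suppose $|z|\le1$ and $z$ makes an angle of at most $\pi/3$ with $v(y)$. Monotonicity gives $|v(y+z)|\ge|v(y)|/2-1$. By (2), also $|\phi(y+z)-\phi(y)|\le2|v(y)|+2|v(y+z)|+1$. Hence $\Lambda(y)\le C\Lambda(y+z)$. Averaging over this cone yields $\int\Lambda^{p-1}d\nu\le C\int\Lambda^{p-1}N$.

We have shown that
$$\int|v|^{2p}\le C\int\Lambda^{p-1}(|\nabla u|^2+N).$$
Take expectations and apply Hölder's inequality, using $s>p-1$, (8) and (10). This gives $V^p\le Cb_n(a_n+V)^{p-1}$. Since $b_n\le Ca_n$,
$$V\le Cb_n^{1/p}a_n^{1-1/p}.\tag{11}$$
For $d\ge5$, it follows that all moments of $v$, $\phi$ and $\Sigma[v]$ are bounded.

**Step 3: replacing $u$ by $q$.** Condition on $Y$, and let $\zeta$ be smooth with mean zero. Put
$$A=\sum_j(m_j-1)\zeta(Y_j),\qquad B=\sum_{i<n}\zeta(X_i).$$
For small $t$, Proposition 3.1(b) with $f=(1+t\zeta)/n$ gives
$$\mathbb E\Big[\prod_{i<n}(1+t\zeta(X_i))\int_{C_j}(1+t\zeta)\Big]=1 .$$
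The coefficient of $t$ shows that $\mathbb E[m_jB]=-\mathbb E\int_{C_j}\zeta$. Hence $\mathbb E[AB]=-\mathbb E\int\zeta\cdot(\zeta\circ\tau)$.

By (3), $\mathbb EA^2\le\sum_j\zeta(Y_j)^2=\mathbb E\int(\zeta\circ\tau)^2$. Also $\mathbb EB^2\le\int\zeta^2$. Therefore
$$\mathbb E(A+B)^2\le\mathbb E\int(\zeta\circ\tau-\zeta)^2 .$$
For $\zeta=g(x-\cdot)$ we have $A+B=q(x)-u(x)$. Averaging over $x$ and $Y$ gives
$$\|q-u\|_2^2\le\|v\|_2^2\int|\nabla g|^2\le Cb_nV .$$
Combine this with (10) and (11) for $p=3$. ∎

## Appendix D. Proof of stability under distant changes

Throughout this appendix $d\ge5$.

### D.1 Preparation

Root $\mathcal T$ at the label $o$ of the cell containing $X_n$. Define the reduced costs
$$r_{ij}=\operatorname{dist}(X_i,Y_j)^2+w_j-\phi(X_i)\ge0 .$$
Let $M$ match $X_n$ to $Y_o$, and every other $X_i$ to the child endpoint of its edge. This is the only perfect matching with zero reduced cost. It is therefore the unique optimal matching, and $F=\sum_i\phi(X_i)-\sum_jw_j$. We call $\phi(X_i)$ and $-w_j$ the *prices* of $X_i$ and $Y_j$.

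The *height* of a vertex is the length of its longest descending path. A point $x$ of an edge is *$(\delta,r)$-ambiguous* if some third site $y$, with label $j$, satisfies
$$|x-y|\le r\qquad\text{and}\qquad|x-y|^2+w_j\le\phi(x)+\delta .$$
Let $A_{\delta,r}$ be the number of ambiguous $X_i$ with $i<n$.

Section D.3 shows that the expected sum of squared prices is $O(n)$, and that
$$\lim_{H\to\infty}\limsup_n\frac1n\,\mathbb E\#\{j:\operatorname{height}(j)\ge H\}=0,\tag{12}$$
$$\lim_{\delta\to0}\limsup_n\frac1n\,\mathbb EA_{\delta,r}=0\quad\text{for every }r.\tag{13}$$

### D.2 Proof of Proposition 3.3

**Step 1: a local matching.** Place a grid of $\lfloor L/R\rfloor^d$ disjoint cubes of side $R$ in $\mathbb T$, and set $\theta=\sqrt R$. In each cube take the partial matching that minimizes its cost plus $\theta$ times the number of unmatched points. It is almost surely unique. Let $M'$ be the union of these matchings, and $U$ the total number of unmatched points.

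Let $B$ count the points whose pair in $M$ is not contained in one cube. Translation invariance gives $\mathbb EB\le Cn(1/R+R/L)$. Comparison with the restriction of $M$ gives
$$\operatorname{cost}(M')+\theta U\le F+\theta B .$$
In particular $\mathbb E\operatorname{cost}(M')\le Cn$ for large $n$.

Now $\operatorname{cost}(M')$ equals $F+\sum_{M'}r_{ij}$ minus the prices of the unmatched points. Hence
$$\sum_{M'}r_{ij}+\frac\theta2U\le\theta B+\sum_{\text{all points}}(\text{price}-\theta/2)_+ .$$
The expectation of the right side is at most $CnR^{-1/2}+o(n)$.

**Step 2: the matchings nearly agree.** Call $j$ *defective* unless $M'$ matches $Y_j$ to the point on a tree edge incident to $j$. The number of defective vertices is at most
$$1+U+r^{-2}\operatorname{cost}(M')+\delta^{-1}\sum_{M'}r_{ij}+A_{\delta,r}.$$
If neither $j$ nor any of its descendants is defective, induction from the leaves shows that $M'$ and $M$ agree at $Y_j$. A defective vertex has at most $H$ ancestors of height less than $H$, counting itself. Thus
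$$|M\setminus M'|\le\#\{j:\operatorname{height}(j)\ge H\}+H\,\#\{\text{defective vertices}\}.$$
Choose $H$, $r$, $\delta$ and $R$ in this order. By (12) and (13),
$$\lim_{R\to\infty}\limsup_n\frac1n\mathbb E|M\setminus M'|=0.\tag{14}$$

**Step 3: $v$ is quasi-local.** For $z\in[0,R)^d$, put $X_n$ at $x$ and solve the penalized problem in $x-z+[0,R)^d$. Let $v_z(x)$ be the displacement from $x$ to its partner, or zero if it has none. By (14), exchangeability and translation invariance, the average over $z$ of $\mathbb P(v_z(0)\ne v(0))$ tends to zero as $n\to\infty$ and then $R\to\infty$.

Project $v_z$ onto a large fixed ball and average over $z$. The result is a local field. Since $\|v\|_4\le C$, these fields approximate $v$ in $L^2$.

**Step 4: $\phi$ is quasi-local.** Let $\eta_\lambda=\lambda^{-d}\eta(\cdot/\lambda)$. For fixed $\lambda$, the field
$$(\phi-\phi*\eta*\eta_\lambda)(x)=-2\int\!\!\int_0^1z\cdot v(x-tz)\,dt\,(\eta*\eta_\lambda)(z)\,dz$$
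is quasi-local. It suffices to show that $\limsup_n\|\phi*\eta*\eta_\lambda\|_2\to0$ as $\lambda\to\infty$.

We use (9). By (4) and Parseval's identity, $\limsup_n\|u*\eta_\lambda\|_2^2\le C\lambda^{4-d}$.

Next, let $\chi$ be local with $\|v-\chi\|_2\le1$. Then $\Sigma[\chi]$ is local, and
$$\|\Sigma[v]-\Sigma[\chi]\|_1\le C\big\|\,|v-\chi|\,(|v|^2+|v|+|\chi|)\big\|_1\le C\|v-\chi\|_2 .$$
By Efron–Stein, the entries of $\Sigma[\chi]*\eta_\lambda(0)$ have variance at most $C_\chi\lambda^{-d}$. Hence $\Sigma[v]*\eta_\lambda-\mathbb E\Sigma[v]$ tends to zero in $\|\cdot\|_1$, as $n\to\infty$ and then $\lambda\to\infty$. Its third moment is bounded, so it also tends to zero in $\|\cdot\|_2$. The operator in (9) is bounded on $L^2$ and annihilates the constant $\mathbb E\Sigma[v]$. This completes the proof. ∎

### D.3 Auxiliary lemmas

Let $\rho_j$ be the largest distance from a point of $C_j$ to its site. Let $s_j$ be the distance from that site to the nearest other site.

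**Lemma D.1 (Moments).** *All moments of $w_1$ and $\rho_1$ are bounded, and $\rho_1^{d-1}/s_1$ is bounded in $L^2$. The expected sum of squared prices and $\mathbb E\sum_ec_e$ are both $O(n)$.*

*Proof.* On $C_j$ we have $w_j=\phi-|v|^2$. Shrinking $C_j$ by a factor $1/4$ toward its farthest point shows that $\int_{C_j}|v|^p\ge cm_j\rho_j^p$. So Proposition 3.2 bounds $\mathbb E[m_1\psi^p]$ for $\psi=|w_1|+\rho_1$ and every $p$. By (3),
$$\mathbb E\psi^p\le(\mathbb Em_1\psi^{3p})^{1/3}(\mathbb Em_1^{-1/2})^{2/3}\le C .$$

For $(i,j)\in M$ we have $\phi(X_i)=\operatorname{dist}(X_i,Y_j)^2+w_j$. By exchangeability, the expected sum of the fourth powers of these distances is $n\|v\|_4^4$. This bounds the prices.

Finally, convexity gives $\sum_{e\ni j}c_e\le C\rho_j^{d-1}/s_j$, and $\mathbb Es_1^{-4}\le C$ because $d\ge5$. ∎

**A random walk.** Condition on $(Y,w)$. Let $(\xi_t)_{t\in\mathbb R}$ be the stationary walk on labels that leaves $j$ through each incident edge $e$ at rate $c_e/m_j$. It is reversible with law $\pi_j=m_j/n$. During $[0,An]$ it crosses $e$ on average $2Ac_e$ times.

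Let $\mathcal T_t$ consist of the last edge, before time $t$, by which the walk left each $j\ne\xi_t$. The Markov chain tree theorem (Anantharam and Tsoucas, 1989) states that $\mathcal T_t$ is a spanning tree rooted at $\xi_t$, with probability proportional to the product of its jump rates. Here that product is proportional to $m_{\xi_t}\prod_{e\in\mathcal T_t}c_e$.

Thus $(\mathcal T_t,\xi_t)$ has the law of $(\mathcal T,o)$. Moreover, the unrooted tree $\mathcal T_0$ is independent of $(\xi_t)_{t\ge0}$.

**Lemma D.2 (Hitting large sets).** *Let $\alpha=(d-1)/(2d)$ and $\gamma(s)=s^{-\alpha}+s^{-2\alpha}$. Given $(Y,w)$, consider disjoint sets of labels, each with total cell volume at least $s$. The expected number of these sets not visited during $[0,An]$ is at most $Cn\gamma(s)/(As)$.*

*Proof.* Let $J$ be one of the sets, and $\Omega\subset\mathbb T$ the union of its cells. Regard functions $f$ on labels as piecewise constant functions on $\mathbb T$, and write $f_\Omega$ for the average over $\Omega$. Define
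$$\mathcal R(J)=\sup_f\frac{(f_\Omega-f_{\mathbb T})^2}{\sum_ec_e(\nabla_ef)^2},$$
where $\nabla_ef$ is the jump of $f$ across $e$. By the spectral theorem, the time average of $1_J(\xi_t)/\pi(J)$ over $[0,An]$ has variance at most $2\mathcal R(J)/A$. Its mean is one, so this also bounds the probability of missing $J$.

Set
$$h(x)=\frac1{|\Omega|}\int_\Omega\operatorname{dist}(x,z)^{1-d}dz,\qquad\kappa=\sum_e\ell_e\,\mathcal H^{d-1}|_e .$$
The bound on $\nabla G$ gives $|f_\Omega-f_{\mathbb T}|\le C\sum_e|\nabla_ef|\int_eh$. By Cauchy–Schwarz,
$$\mathcal R(J)\le C\int h^2d\kappa .$$
The divergence of $v$ is $-d$ inside the cells, and its singular part is at least $\kappa$. Its total integral is zero, so $\kappa(\mathbb T)\le dn$.

We have $h\le C|\Omega|^{-2\alpha}$. Split the integral defining $h$ at distance one. In the square of the near part, bound one factor by this supremum. In the square of the far part, bound the power $1/2$ by the supremum and apply Jensen's inequality to the power $3/2$. This gives
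$$h(x)^2\le\frac{C\gamma(s)}s\int_\Omega k(x-z)\,dz,\qquad k(z)=\min\{|z|^{1-d},|z|^{3(1-d)/2}\},$$
with $|z|$ the torus distance from $z$ to $0$. The integral of $k$ is bounded because $d>3$. Integrate against $\kappa$ and sum over the disjoint sets. ∎

**Lemma D.3 (Few vertices are high).** *Equation (12) holds.*

*Proof.* Fix integers $H,K$ and small $A,\beta>0$. We count the high vertices of $\mathcal T_{An}$.

Define the *core* of the unrooted tree $\mathcal T_0$ as the set of vertices from which two edge-disjoint paths of length $H$ start. It is a subtree, and the trees hanging from it have depth at most $H$.

Each leaf of the core carries its own hanging path of length $H$, so the core has at most $n/H$ leaves. Its vertices of degree two therefore form at most $2n/H$ paths. Divide each such path into consecutive *blocks* of $K$ vertices and a shorter remainder. All but $8Kn/H$ core vertices lie in a block that has another block on each side.

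Suppose $j$ is not visited during $[0,An]$. In $\mathcal T_{An}$, visited vertices have visited parents, and unvisited vertices keep their parents from $\mathcal T_0$. So a descending path from $j$ in $\mathcal T_{An}$ is an unvisited descending path in $\mathcal T_0$. There are two cases in which this bounds the height.

- If $j$ is outside the core, its height in $\mathcal T_0$ is less than $H$, with at most $H$ exceptions. Indeed, an exceptional vertex has no path of length $H$ through its parent. The exceptions therefore lie on one path from the root, at depths less than $H$.
- If $j$ lies in a block whose two neighboring blocks are visited, its height in $\mathcal T_{An}$ is at most $2K+H$.

The number of vertices of height greater than $2K+H$ is thus at most
$$\#\{\text{visited vertices}\}+H+8Kn/H+2K\,\#\{\text{unvisited blocks}\}.$$
The first term has mean at most $1+CAn$, by Lemma D.1.

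In a block of volume less than $\beta K/2$, at least half the vertices have $m_j<\beta$. By (3), such blocks contain at most $2\beta n$ vertices on average. Lemma D.2 applies to the remaining blocks, since the blocks are independent of the future walk.

After division by $n$, the upper limit of the expectation is at most
$$C\Big\{A+\beta+\frac{\gamma(\beta K/2)}{A\beta}+\frac KH\Big\}.$$
Choose $A$ and $\beta$ small, then $K$ large, then $H$ large. ∎

**Lemma D.4 (Few near ties).** *Equation (13) holds.*

*Proof.* Let $\beta_e$ be the ambiguous fraction of the area of $e$. By Proposition 3.1(c), $\mathbb EA_{\delta,r}=\mathbb E\sum_{e\in\mathcal T_{An}}\beta_e$ for every $A>0$.

Each edge of $\mathcal T_{An}$ was either crossed during $[0,An]$ or is the parent edge of an unvisited vertex. Applying (3) and Lemma D.2 to single labels gives, for every $s>0$,
$$\frac1n\mathbb EA_{\delta,r}\le\frac{2A}n\,\mathbb E\sum_ec_e\beta_e+s+\frac{C\gamma(s)}{As}.$$
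We may take $s$ small and then $A$ large. It therefore suffices to show that $\limsup_nn^{-1}\mathbb E\sum_ec_e\beta_e\to0$ as $\delta\to0$.

Let $\Xi$ be the sum of $c_e\beta_e$ over edges joining label $1$ to a label $j$ with $\rho_j\le\rho_1$. Then $\mathbb E\sum_ec_e\beta_e\le n\mathbb E\Xi$. Moreover $\Xi\le C\rho_1^{d-1}/s_1$, which is bounded in $L^2$.

Let $y$ be the site of $C_1$. On the event $\rho_1\le\rho$, the second and third sites $y',y''$ involved in $\Xi$ are within $2\rho+r$ of $y$. The reduced cost of $y''$ is affine on the edge between $y$ and $y'$. Its slope there is twice the distance from $y''$ to the line $yy'$. Hence, on this event,
$$\Xi\le C\rho^{d-2}\delta\sum_{y',y''}\frac1{|y-y'|\operatorname{dist}(y'',yy')},$$
where the sum runs over pairs of distinct other sites in that ball.

The sum depends only on $Y$ and converges in law to a finite variable. Since $\rho_1$ is tight, $\Xi\to0$ in probability as $n\to\infty$ and then $\delta\to0$. The $L^2$ bound gives the same conclusion for $\mathbb E\Xi$. ∎

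## References

- Ajtai, M., Komlós, J. and Tusnády, G. (1984). On optimal matchings. *Combinatorica* 4.
- Aldous, D. (2001). The ζ(2) limit in the random assignment problem. *Random Structures Algorithms* 18.
- Ambrosio, L., Stra, F. and Trevisan, D. (2019). A PDE approach to a 2-dimensional matching problem. *Probab. Theory Related Fields* 173.
- Anantharam, V. and Tsoucas, P. (1989). A proof of the Markov chain tree theorem. *Statist. Probab. Lett.* 8.
- Aurenhammer, F., Hoffmann, F. and Aronov, B. (1998). Minkowski-type theorems and least-squares clustering. *Algorithmica* 20.
- Austern, M. and Zhou, W. (2020). Asymptotics of cross-validation. arXiv:2001.11111.
- Barthe, F. and Bordenave, C. (2013). Combinatorial optimization over two random point sets. *Séminaire de Probabilités* XLV.
- Caracciolo, S., Lucibello, C., Parisi, G. and Sicuro, G. (2014). Scaling hypothesis for the Euclidean bipartite matching problem. *Phys. Rev. E* 90.
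- Chatterjee, S. (2008). A new method of normal approximation. *Ann. Probab.* 36.
- del Barrio, E., Giné, E. and Utzet, F. (2005). Asymptotics for $L_2$ functionals of the empirical quantile process, with applications to tests of fit based on weighted Wasserstein distances. *Bernoulli* 11.
- del Barrio, E. and Loubes, J.-M. (2019). Central limit theorems for empirical transportation cost in general dimension. *Ann. Probab.* 47.
- Goldman, M. and Huesmann, M. (2022). A fluctuation result for the displacement in the optimal matching problem. *Ann. Probab.* 50.
- Goldman, M., Huesmann, M. and Otto, F. (2021). Quantitative linearization results for the Monge–Ampère equation. *Comm. Pure Appl. Math.* 74.
- Goldman, M. and Trevisan, D. (2021). Convergence of asymptotic costs for random Euclidean matching problems. *Probab. Math. Phys.* 2.
- Hall, P. (1984). Central limit theorem for integrated square error of multivariate nonparametric density estimators. *J. Multivariate Anal.* 14.
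- Hutchcroft, T. (2018). Interlacements and the wired uniform spanning forest. *Ann. Probab.* 46.
- Kissel, N. and Lei, J. (2022). Black-box model confidence sets using cross-validation with high-dimensional Gaussian comparison. arXiv:2211.04958.
- Ledoux, M. (2019). A fluctuation result in dual Sobolev norm for the optimal matching problem. Unpublished note.
- Mordant, G. (2026). A central limit theorem for the random assignment problem. Preprint.
- Panaretos, V. and Zemel, Y. (2019). Statistical aspects of Wasserstein distances. *Annu. Rev. Stat. Appl.* 6.
- Sommerfeld, M. and Munk, A. (2018). Inference for empirical Wasserstein distances on finite spaces. *J. R. Stat. Soc. B* 80.
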